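\documentclass[10pt]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{mathrsfs}
\usepackage{enumerate}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\sE}{\mathscr{E}}
\newcommand{\sD}{\mathscr{D}}
\newcommand{\sL}{\mathscr{L}}
\newcommand{\sM}{\mathscr{M}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\title[]{Quasi-symmetric rigidity of unimodal maps with a real critical order}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{37E05, 37E20, 30C62}
\keywords{Interval maps, quasi-symmetric rigidity, non-integer critical order, Epstein class, pull-back argument}

\begin{document}

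\begin{abstract}
Consider a unimodal map of the Epstein class whose critical order is a real number $\ell\geq 4$ and whose periodic points are all repelling. We prove that it is quasi-symmetrically conjugate to a map $|x|^\ell+c$, and deduce that every topological conjugacy between two such maps of the same order is quasi-symmetric. No assumption is made on the combinatorics. In particular, this settles the quasi-symmetric rigidity problem for non-integer orders $\ell>4$ in the Epstein class.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

The topological type of a unimodal map without periodic attractors is determined by the itinerary of its critical point. Two maps of the same type usually have different multipliers, so the conjugacy between them is not smooth. One can still ask whether it distorts the geometry by a bounded amount at every scale.

A homeomorphism $h$ between intervals is \emph{quasi-symmetric} if the ratio $|h(J_1)|/|h(J_2)|$ is bounded over all pairs of adjacent intervals $J_1,J_2$ of equal length. Sullivan proposed to show that conjugacies between interval maps are quasi-symmetric, see~\cite{Sul92}. This is now known when the critical orders are integers, through methods of complex dynamics. For a non-integer order the map has no holomorphic extension around its critical point, and the problem has remained open, see~\cite[Question~4.11]{vS10} and the introduction of~\cite{ClavS18}.

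In this paper we solve the problem for orders $\ell\geq4$ in the Epstein class. Put $I=[-1,1]$, and for an open interval $J$ put $\C_J:=(\C\setminus\R)\cup J$. Given $\ell>1$, a map $f:I\to I$ belongs to the \emph{Epstein class} $\sE_\ell$ if
$$\Psi(f(x))=|x|^\ell ,$$
where $\Psi:[f(0),1]\to[0,1]$ is an increasing homeomorphism that extends to a univalent map on $\C_J$ for some open interval $J\supset I$. This class is infinite dimensional, and it is the usual setting of real renormalization theory, see~\cite{Sul92, dMvS93}. It contains the maps
$$Q_s(x):=s+(1-s)|x|^\ell,\qquad s\in[-1,0],$$
each of which is affinely conjugate to $|x|^\ell+c$ with $c=s(1-s)^{1/(\ell-1)}$. We call a unimodal map \emph{aperiodic} if all of its periodic points are hyperbolic repelling.

Our main results are the following.

\begin{theorem}\label{thm:rigid}
Let $\ell\geq4$ be a real number and let $f,g\in\sE_\ell$ be aperiodic. Then the following statements are equivalent.
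\begin{enumerate}[(1).]
\item $f$ and $g$ are topologically conjugate;
\item $f$ and $g$ are quasi-symmetrically conjugate;
\item There is $s$ such that both $f$ and $g$ are quasi-symmetrically conjugate to $Q_s$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:straight}
Let $\ell\geq4$ be a real number. Every aperiodic map in $\sE_\ell$ is quasi-symmetrically conjugate to $Q_s$ for some $s\in[-1,0)$.
\end{theorem}

The conjugacy between two aperiodic maps of $\sE_\ell$ is unique, so Theorem~\ref{thm:rigid} says that it is always quasi-symmetric. Theorem~\ref{thm:straight} is a real counterpart of the straightening theorem of Douady and Hubbard~\cite{DouHub85}.

Quasi-symmetric rigidity was proved for real quadratic polynomials by Lyubich~\cite{Lyu97} and by Graczyk and \'Swi\c{a}tek~\cite{GraSwi97}, for real polynomials with real critical points of even order by Kozlovski, Shen and van Strien~\cite{KSvS07}, and for $C^3$ maps with integer orders by Clark and van Strien~\cite{ClavS18}. For real orders, it was known under restrictions on the combinatorics: for critically finite maps~\cite{Jia93}, for topologically exact maps without recurrent critical points~\cite{Li13}, and for infinitely renormalizable maps of bounded type~\cite[Chapter~4]{Jia96}. See~\cite{EstdF18} for critical circle maps. Recently Smania~\cite{Sma26} proved monotonicity of entropy and density of hyperbolicity in the family $|x|^\ell+c$ for every $\ell>1$. We use his preprint only to pass from Theorem~\ref{thm:straight} to Theorem~\ref{thm:rigid}. Our method does not cover orders $\ell<4$, nor smooth maps outside the Epstein class.

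The core of the proof is a substitute for the pull-back argument of Sullivan and Thurston. The two real inverse branches of $|x|^\ell$ send the upper half-plane onto two sectors of angle $\pi/\ell$. Between them lies a gap, which for general $\ell$ cannot be filled by reflecting a quasiconformal map. We therefore use no quasiconformal extension. Instead we measure a homeomorphism $h$ by the size of $\int (u\circ h)\,dv$ for harmonic functions $u$ and $v$. This is the symplectic pairing on the Sobolev space of order $1/2$, whose relation with quasi-symmetry is due to Beurling and Ahlfors~\cite{BeuAhl56} and to Nag and Sullivan~\cite{NagSul95}. When $\ell>4$ the gap is wider than the two sectors together. We show that its contribution to the pairing can then be estimated without loss, provided the distortion of $h$ is \emph{large} (Proposition~\ref{p:gap} in~\S\ref{sec:gap}). In~\S\ref{sec:approx} we approximate a given map by critically finite maps with a quadratic critical point (Proposition~\ref{p:approx}). In~\S\ref{sec:uniform} we deduce that their conjugacies with the corresponding model maps are uniformly quasi-symmetric (Proposition~\ref{p:uniform}).

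\begin{proof}[Proof of Theorem~\ref{thm:straight}]
Let $f\in\sE_\ell$ be aperiodic. By the facts recalled in~\S\ref{sec:approx}, it is topologically conjugate to some $Q_s$. The conjugacy is known to be quasi-symmetric in three cases. If $\ell=4$, both maps are real analytic with critical points of the same order, and~\cite[Theorem~1.1]{ClavS18} applies. If $f(0)=-1$, both maps are topologically exact with a non-recurrent critical point, so both are quasi-symmetrically conjugate to the full tent map by~\cite[Theorem~1]{Li13}. If $f$ is infinitely renormalizable of bounded type, this is the theorem of Jiang on conjugacies between such maps with negative Schwarzian derivative~\cite[Chapter~4]{Jia96}. In all the other cases the theorem follows from Propositions~\ref{p:approx} and~\ref{p:uniform}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rigid}]
Clearly $(3)\Rightarrow(2)\Rightarrow(1)$. Assume $(1)$, and let $Q_s$ and $Q_{s'}$ be given by Theorem~\ref{thm:straight} for $f$ and $g$. By~\cite[Theorems~1.1 and~1.2]{Sma26}, the number of laps of each iterate of $Q_t$ is monotone in $t$, and the parameters $t$ for which the critical point tends to an attracting cycle are dense. So if $s\neq s'$, there is such a parameter $t$ for which all the iterates of $Q_t$ and $Q_s$ have the same lap numbers. The lap numbers determine the kneading determinant~\cite{MilThu88}, whose coefficients are periodic for $Q_t$ and are not for $Q_s$. Hence $s=s'$.
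\end{proof}

\subsection{Notations}
From now on $\ell>4$ is fixed. We denote by $\HH$ the upper half-plane, by $dA$ the area measure, and by $E(u)=\int|\nabla u|^2dA$ the energy of a function. For an interval $U$, $W^s(U)$ is the $L^2$ Sobolev space of order $s$, and $W^{-1}(U)$ is the dual of $W^1_0(U)$. The Fourier transform in the variable $x$ is unitary and is denoted by a hat. The letter $C$ stands for positive constants that may change from line to line.

\section{Approximation by critically finite maps}\label{sec:approx}

Fix an aperiodic map $f\in\sE_\ell$, with $\Psi$ and $J$ as above. For $\eps\geq0$ and $s\in[-1,0]$ put
$$\Psi_{\eps,s}(z):=\eps^\ell+\big((1+\eps^2)^{\ell/2}-\eps^\ell\big)\frac{\Psi(z)-\Psi(s)}{1-\Psi(s)},$$
and define $f_{\eps,s}:I\to I$ by
$$\Psi_{\eps,s}(f_{\eps,s}(x))=(x^2+\eps^2)^{\ell/2}.$$
Then $f_{\eps,s}(0)=s$, $f_{\eps,s}(\pm1)=1$ and $f=f_{0,f(0)}$. Let $Q_{\eps,s}$ be the maps obtained in the same way with the identity in place of $\Psi$, so that $Q_{0,s}=Q_s$. If $F$ is one of these maps, we write $\eps_F$ and $\Psi_F$ for the corresponding data, and $c_F$ for the zero of $\Psi_F$. This zero exists for every $Q_{\eps,s}$, and for $f_{\eps,s}$ when $(\eps,s)$ is close to $(0,f(0))$. It satisfies $c_F\leq F(0)$, with equality only if $\eps_F=0$.

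The goal of this section is the following proposition.

\begin{proposition}\label{p:approx}
Assume that $f(0)>-1$ and that $f$ is not infinitely renormalizable of bounded type. Then there are $s\in(-1,0)$ and maps $F_n=f_{\eps_n,s_n}$ and $G_n=Q_{\eps_n',s_n'}$ with the following properties.
\begin{enumerate}[1.]
\item $\eps_n,\eps_n'>0$, $(\eps_n,s_n)\to(0,f(0))$ and $(\eps'_n,s'_n)\to(0,s)$;
\item $F_n$ and $G_n$ are aperiodic and have finite critical orbits;
\item There is a conjugacy $h_n$ from $F_n$ to $G_n$, and $h_n(c_{F_n})=c_{G_n}$;
\item $h_n$ converges uniformly to a conjugacy from $f$ to $Q_s$.
\end{enumerate}
\end{proposition}

All the maps above have a non-flat critical point and negative Schwarzian derivative. The fixed point $1$ is repelling for every $Q_{\eps,s}$, and for $f_{\eps,s}$ close to $f$. We use the following standard facts on such maps, see~\cite[Chapter~II]{dMvS93} and~\cite{MilThu88}. We count the kneading sequence of a periodic critical point as periodic.
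\begin{enumerate}[(K1)]
\item A map is aperiodic if and only if its kneading sequence is not periodic. In that case the preimages of $0$ are dense. Two aperiodic maps with the same kneading sequence are conjugate by a unique homeomorphism. It is odd and increasing, and it depends continuously on the two maps, since the preimages of $0$ do.
\item Along a path of maps that is continuous in the $C^1$ topology, every admissible sequence between the kneading sequences of the endpoints occurs. If maps converge in the $C^1$ topology and their kneading sequences converge to a non-periodic admissible sequence, then this is the kneading sequence of the limit.
\item Strictly between a periodic kneading sequence and a non-periodic one there is a strictly preperiodic one, unless the non-periodic one is infinitely renormalizable with period two from some level on.
\end{enumerate}
To see (K3), note that if the entropies differ, then a critically finite tent map provides the sequence. If they are equal and positive, both sequences are renormalizable in the same way, and we pass to the renormalizations. This can happen only finitely many times, and the only non-periodic sequence of zero entropy is that of Feigenbaum.

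\begin{lemma}[Theorem~C, \cite{Koz03}]\label{l:koz}
Consider a real analytic family of real analytic unimodal maps with negative Schwarzian derivative and a non-degenerate critical point. If two members have different kneading sequences, then the members whose critical point tends to a periodic attractor are dense.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{p:approx}]
For each $\eps>0$, Lemma~\ref{l:koz} applies to the family $f_{\eps,s}$, $s\in(-1,0)$. So there are parameters with $\eps>0$ and a periodic kneading sequence arbitrarily close to $(0,f(0))$. Join them to $(0,f(0))$ by segments. By (K2) and (K3) we obtain maps $F_n=f_{\eps_n,s_n}$ with strictly preperiodic kneading sequences, such that $\eps_n>0$ and $(\eps_n,s_n)\to(0,f(0))$. By (K1) they are aperiodic and critically finite. We may assume that $c_{F_n}>-1$.

Choose $\eps_*$ so large that $c_G<-1$ for every $G=Q_{\eps_*,s}$. For a fixed $n$, let $Z$ be the set of $(\eps,s)\in[0,\eps_*]\times[-1,0]$ for which $Q_{\eps,s}$ has the kneading sequence of $F_n$. By (K2) the set $Z$ is closed and meets every path from $\{s=-1\}$ to $\{s=0\}$. Hence it contains a continuum joining $\{\eps=0\}$ to $\{\eps=\eps_*\}$. On this continuum let $h$ be the conjugacy from $F_n$ to $G=Q_{\eps,s}$, and consider the continuous function $c_G-h(c_{F_n})$. It is negative for $\eps=\eps_*$. For $\eps=0$ it equals $h(F_n(0))-h(c_{F_n})>0$. So it has a zero with $\eps>0$, which gives $G_n$ and $h_n$.

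Passing to a subsequence, $G_n$ converges to a map $G=Q_{\eps,s}$. By (K2) it has the kneading sequence of $f$, and by (K1) the maps $h_n$ converge to the conjugacy $h$ from $f$ to $G$. Finally $c_G=\lim h_n(c_{F_n})=h(f(0))=G(0)$, so $\eps=0$.
\end{proof}

\section{Harmonic functions on the gap}\label{sec:gap}

In logarithmic coordinates, the half-plane, the gap, and the union of the gap with the two sectors become the strips
$$S:=\{0<\Im z<\pi\},\qquad L:=\{|\Im z|\leq T\},\qquad \Sigma:=\{|\Im z|<T+\pi\},$$
where $T:=(\ell/2-1)\pi$. Our assumption $\ell>4$ means that $T>\pi$. The goal of this section is Proposition~\ref{p:gap}, which involves no dynamics. To state it we need a modification of the energy that satisfies a Harnack inequality.

\subsection{The mass of a harmonic function}
Let $D\subsetneq\C$ be a simply connected domain, with hyperbolic metric $\rho_D|dz|$ of curvature $-1$ and distance $d_D$. Let $u$ be a real harmonic function on $D$ of finite energy. A \emph{majorant} of $u$ is a function $p\in L^2(D)$ such that $p\geq|\nabla u|$ and $p(z)/\rho_D(z)\leq e^{3d_D(z,\zeta)}p(\zeta)/\rho_D(\zeta)$ for all $z,\zeta$. We refer to the last condition as the Harnack inequality. Unless another majorant is specified, we use the following maximal function of Peetre type~\cite{Pee75}:
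$$p_u(z):=\rho_D(z)\sup_{\zeta\in D}\frac{|\nabla u(\zeta)|}{\rho_D(\zeta)}e^{-3d_D(z,\zeta)}.$$
For a constant $\delta\in(0,1)$ to be fixed below, the \emph{mass} of $u$ is the measure
$$d\nu_u:=\big((1-\delta)|\nabla u|^2+\delta p_u^2\big)\,dA.$$

\begin{lemma}\label{l:mass}
The following properties hold, with absolute constants.
\begin{enumerate}[1.]
\item $p_u$ is the least majorant of $u$, and $\nu_u(D)\leq CE(u)$.
\item If $\phi:D'\to D$ is univalent, holomorphic or anti-holomorphic, then $|\phi'|\,p_u\circ\phi$ is a majorant of $u\circ\phi$. In particular $\phi_*\nu_{u\circ\phi}\leq\nu_u$.
\item If $D=S$ and $\nabla u$ is bounded, then
$$\nu_u(S)\leq\int_\R m(\xi)\int_0^\pi|\widehat{\nabla u}(\xi,y)|^2\,dy\,d\xi,\qquad m(\xi):=1+C_1\delta\min(\xi^2,1).$$
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\rho=\rho_D$, $d=d_D$, and let $g=u_x-iu_y$, which is holomorphic.

1. By the mean value inequality on hyperbolic unit disks,
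$$(p_u/\rho)^2(z)\leq C\int e^{-6d(z,\zeta)}|g(\zeta)|^2dA(\zeta).$$
Integrating with respect to hyperbolic area gives $\int p_u^2\,dA\leq CE(u)$. The rest is immediate.

2. By conformal invariance we may assume that $\phi$ is an inclusion. Put $\rho'=\rho_{D'}$. Pick's inequality~\cite{Pic17} states that a univalent self-map $a_1z+a_2z^2+\cdots$ of the unit disk satisfies $|a_2|\leq2|a_1|(1-|a_1|)$. In invariant form this reads $|\nabla\log(\rho'/\rho)|\leq2(\rho'-\rho)$. Hence $|\nabla\log(p_u/\rho')|\leq3\rho+2(\rho'-\rho)\leq3\rho'$.

3. Here $\rho=1/\sin y$ and $|\nabla\log\rho|\leq\rho$, so $p_u(z)\leq\max_\zeta|g(\zeta)|e^{-2d(z,\zeta)}$. If the maximum is attained at a point $\zeta\neq z$, then moving $\zeta$ towards $z$ shows that $|g'(\zeta)|\geq2\rho(\zeta)|g(\zeta)|$. By the mean value inequality we obtain
$$p_u(z)^2\leq|g(z)|^2+C\int e^{-4d(z,\zeta)}|g'(\zeta)|^2dA(\zeta).$$
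Since $\rho(\zeta)\leq e^{d(z,\zeta)}\rho(z)$, we have $\int e^{-4d(z,\zeta)}dA(z)\leq C\rho(\zeta)^{-2}$. Therefore
$$\int p_u^2\,dA\leq E(u)+C\int|g'|^2\sin^2y\,dA.$$
Finally $|\hat g(\xi,y)|^2$ is proportional to $e^{-2\xi y}$, and
$$\xi^2\int_0^\pi e^{-2\xi y}\sin^2y\,dy\leq C\min(\xi^2,1)\int_0^\pi e^{-2\xi y}dy.\qedhere$$
\end{proof}

Put $\lambda_t(\xi):=t\xi\coth(t\xi)$. Since $T>\pi$, we have $\lambda_T/\lambda_\pi\geq1+C^{-1}\min(\xi^2,1)$. We fix $\delta$ so small that
\begin{equation}\label{e:delta}
m\leq\lambda_\pi\qquad\text{and}\qquad\lambda_T-m\lambda_\pi\geq C^{-1}\min(\xi^2,|\xi|).
\end{equation}
For a function $b$ on $\R$ put
$$q(b):=\int m\lambda_\pi|\hat b|^2d\xi,\qquad[b]^2:=\int\min(\xi^2,|\xi|)|\hat b|^2d\xi.$$
In the rest of this section, constants depend only on $\ell$.

\subsection{The estimate on the gap}
An increasing homeomorphism $H$ of $(-\infty,0]$ is \emph{$\kappa$-bounded} if for every $b\in C_c^\infty(\R)$,
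\begin{equation}\label{e:carl}
\int_{-\infty}^0b^2\,dH\leq\kappa^2q(b)\qquad\text{and}\qquad\int_{-\infty}^0b^2\,dH^{-1}\leq\kappa^2q(b).
\end{equation}
By Fatou's lemma, \eqref{e:carl} then holds for all continuous $b\in W^{1/2}(\R)$. It implies that $H$ and $H^{-1}$ send unit intervals to intervals of length at most $C\kappa^2$. Put $L^+:=L\cap\{\Re z>0\}$.

\begin{proposition}\label{p:gap}
Let $H$ be $\kappa$-bounded. Let $u$ and $v$ be harmonic functions on $\Sigma$ whose gradients decay exponentially on $L$ as $x\to-\infty$. Let $p_u,p_v$ be any majorants, and $\nu_u,\nu_v$ the masses they define. Put
$$\sL(u,v):=\sum_\pm\pm\int_{-\infty}^0\big(u(H(x),\pm T)-u(0,0)\big)\,\partial_xv(x,\pm T)\,dx.$$
If $\kappa$ is larger than a constant depending only on $\ell$, then
$$|\sL(u,v)|\leq\frac\kappa2(\nu_u+\nu_v)(L)-\frac\kappa C(\nu_u+\nu_v)(L^+).$$
\end{proposition}

The proof is given at the end of this section, after two lemmas. We assume $u(0,0)=0$. Let $\bar v(x)$ be the mean of $v(x,\cdot)$ on $[-T,T]$, and define $\alpha_v$, $b_v$ and $w_v$ by
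$$\alpha_v=\bar v',\qquad v(x,\pm T)=\bar v(x)+w_v(x)\pm Tb_v(x).$$
Thus $(\alpha_v,b_v)$ is the vertical mean of $\nabla v$. Separation of variables gives
\begin{equation}\label{e:fourier}
\frac1{2T}\int_L|\nabla v|^2dA=\int\lambda_T\big(|\hat\alpha_v|^2+|\hat b_v|^2\big)d\xi,\qquad\widehat{w_v'}=(\lambda_T-1)\hat\alpha_v.
\end{equation}
In particular $\|w_v\|_{W^{1/2}}\leq C[\alpha_v]$. We use the same notation for $u$. Put
$$\beta_v:=b_v\circ H^{-1},\quad\beta_u:=b_u\circ H,\quad\mu_v:=\kappa^{-2}dH,\quad\mu_u:=\kappa^{-2}dH^{-1},$$
all extended by zero to $(0,\infty)$. Let $\iota_v=\pm1$ be the sign of $\int\alpha_v\beta_u$, and $\iota_u$ that of $\int\alpha_u\beta_v$. Define
$$\sD:=\frac1{2T}(\nu_u+\nu_v)(L)-\frac2\kappa\Big|\int\alpha_u\beta_v\Big|-\frac2\kappa\Big|\int\alpha_v\beta_u\Big|.$$
For an integer $j$ put $U_j:=(j-5,j+5)$, and denote the mean on $U_j$ by $\langle\cdot\rangle_j$. Define $\sigma_v(j)\geq0$ by
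\begin{multline*}
\sigma_v(j)^2:=\|b_v-\langle b_v\rangle_j\|^2_{W^{1/2}}+\|\alpha_v-\langle\alpha_v\rangle_j\|^2_{L^2}+\|w_v\|^2_{W^{1/2}}+\|\alpha_v-\iota_v\beta_u/\kappa\|^2_{L^2}\\
+\|b_v\,(dx-\mu_v)\|^2_{W^{-1}}+\int_{U_j\times[-T,T]}(p_v^2-\alpha_v^2-b_v^2)\,dA,
\end{multline*}
where all the norms are taken on $U_j$. Define $\sigma_u(j)$ by exchanging $u$ and $v$.

\begin{lemma}\label{l:defect}
The following inequalities hold, as well as those with $u$ in place of $v$.
\begin{enumerate}[1.]
\item $\sum_j\sigma_v(j)^2\leq C\sD$;
\item $p_v(j,0)\leq C\big(|\langle\alpha_v\rangle_j|+|\langle b_v\rangle_j|+\sigma_v(j)\big)$;
\item $|\langle b_v\rangle_j|\cdot\|dx-\mu_v\|_{W^{-1}(U_j)}\leq C\sigma_v(j)$;
\item $\nu_v(L^+)\leq C\sD$.
\end{enumerate}
\end{lemma}

\begin{proof}
1. Let $q'(b):=q(b)-\int b^2d\mu_v$, a non-negative quadratic form by~\eqref{e:carl}. We have $\kappa^{-2}\|\beta_v\|_{L^2}^2=\int b_v^2d\mu_v$. So by~\eqref{e:fourier}, $\sD$ is the sum of
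\begin{multline*}
\frac\delta{2T}\int_L(p_v^2-|\nabla v|^2)\,dA+\int(\lambda_T-1)|\hat\alpha_v|^2+\int(\lambda_T-m\lambda_\pi)|\hat b_v|^2\\+q'(b_v)+\|\alpha_v-\iota_v\beta_u/\kappa\|_{L^2}^2
\end{multline*}
and of the corresponding expression for $u$. All the terms are non-negative. By~\eqref{e:delta}, $[\alpha_v]^2+[b_v]^2\leq C\sD$, and then by~\eqref{e:fourier}, $\int_L(p_v^2-\alpha_v^2-b_v^2)\,dA\leq C\sD$. For $\varphi\in W^1(\R)$, the Cauchy--Schwarz inequality for $q'$ gives
\begin{align*}
\Big|\int\varphi\,b_v\,(dx-\mu_v)\Big|&\leq|q'(b_v,\varphi)|+\Big|\int(m\lambda_\pi-1)\hat b_v\overline{\hat\varphi}\Big|\\
&\leq C\big(q'(b_v)^{1/2}+[b_v]\big)\|\varphi\|_{W^1}.
\end{align*}
So $\|b_v(dx-\mu_v)\|^2_{W^{-1}(\R)}\leq C\sD$. Now $[b]^2$ is comparable to the integral of $|b(x)-b(x')|^2/|x-x'|^2$ over $\{|x-x'|<10\}$, and the intervals $U_j$ have bounded overlap. Part~1 follows.

2. This follows from the last term in $\sigma_v(j)^2$ and the Harnack inequality.

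3. Let $\varphi\in W^1_0(U_j)$ have norm $1$, and put $\psi=(b_v-\langle b_v\rangle_j)\varphi$. Then $q(\psi)\leq C\sigma_v(j)^2$. Since $\mu_v(U_j)\leq C$, \eqref{e:carl} gives $\int|\psi|\,(dx+\mu_v)\leq C\sigma_v(j)$. So we may replace $b_v$ by $\langle b_v\rangle_j$ in the fifth term of $\sigma_v(j)^2$.

4. For $j\geq5$ both $\mu_v$ and $\beta_u$ vanish on $U_j$. By part~3 and the definition of $\sigma_v(j)$, the two means in part~2 are then at most $C\sigma_v(j)$. We conclude by parts~1 and~2 and the Harnack inequality.
\end{proof}

\begin{lemma}\label{l:error}
If $\kappa$ is large, then $\big|\int_{-\infty}^0(w_u\circ H)\,db_v\big|\leq C\sqrt\kappa\,\sD$.
\end{lemma}

\begin{proof}
Choose $0=x_0>x_1>\cdots$ so that for each \emph{cell} $P=[x_{k+1},x_k]$ we have $\min(|P|,|H(P)|)=1$. Both lengths are at most $C\kappa^2$. Let $\Gamma_k$ be the union of the cells containing $x_k$. Let $\eta_k$ be the continuous function that equals $1$ at $x_k$ and $0$ at the other points $x_j$, and that is affine in $x$ on the cells of length $1$ and affine in $H(x)$ on the others. Put
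$$e_k:=\int\eta_k\,(w_u\circ H)\,db_v.$$
Fix $k$ and write $\Gamma=\Gamma_k$. Let $N_v$ and $N_u$ be the sets of integers within distance $1$ of $\Gamma$ and of $H(\Gamma)$, respectively, and put
$$\sigma^2:=\sum_{j\in N_v}\sigma_v(j)^2+\sum_{j\in N_u}\sigma_u(j)^2.$$
Each integer belongs to a bounded number of these sets as $k$ varies. So by Lemma~\ref{l:defect} it suffices to prove that $|e_k|\leq C\sqrt\kappa\,\sigma^2$. If $\sigma=0$ then $e_k=0$. Otherwise, let $t\geq1$ be the least number such that $p_v(j,0)\leq t\sigma$ on $N_v$ and $p_u(j,0)\leq t\sigma$ on $N_u$.

By interior estimates for harmonic functions, the derivatives of any given order of $b_v$ and $w_u$ are at most $Ct\sigma$ on the corresponding intervals $U_j$. The $L^2$ norms of $b_v-\langle b_v\rangle_j$ and of $w_u$ on these intervals are at most $\sigma$. Interpolation therefore gives
\begin{equation}\label{e:interp}
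\|b_v-\langle b_v\rangle_j\|_{C^1(U_j)}\leq C\sigma t^{1/20}\quad(j\in N_v),\qquad\|w_u\|_{C^1(H(\Gamma))}\leq C\sigma t^{1/20}.
\end{equation}
Suppose that $P\subset\Gamma$ is a cell with $|H(P)|=1$ and that $j$ is within distance $1$ of $P$. Then $U_j$ contains a unit interval of $\mu_v$-measure at most $\kappa^{-2}$, so $\|dx-\mu_v\|_{W^{-1}(U_j)}\geq C^{-1}$. By part~3 of Lemma~\ref{l:defect} and~\eqref{e:interp},
\begin{equation}\label{e:long}
\|b_v\|_{W^{1/2}(U_j)}\leq C\sigma_v(j)\qquad\text{and}\qquad\sup_P|b_v|\leq C\sigma t^{1/20}.
\end{equation}
We consider two cases.

(i) $t\leq\kappa^5$. On a cell of length $1$ we estimate the integral directly by~\eqref{e:interp}. On the other cells we integrate by parts and also use~\eqref{e:long}. We obtain $|e_k|\leq C\sigma^2t^{1/10}\leq C\sqrt\kappa\,\sigma^2$.

(ii) $t>\kappa^5$. We first show that $H$ is almost affine on $\Gamma$. Suppose that $p_v(j,0)=t\sigma$ for some $j\in N_v$. The interval $U_j\cap\Gamma$ has length at least $1$, and $|\beta_u|\leq Ct\sigma$ on it. So $|\langle\alpha_v\rangle_j|\leq C\sigma+Ct\sigma/\kappa$. By parts~2 and~3 of Lemma~\ref{l:defect},
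$$|\langle b_v\rangle_j|\geq t\sigma/C\qquad\text{and}\qquad\|dx-\mu_v\|_{W^{-1}(U_j)}\leq C/t.$$
Thus the monotone function $\kappa^{-2}H(\min(x,0))$ is within $C/t$ of a translation in $L^2(U_j)$. By monotonicity it is within $Ct^{-2/3}$ of that translation uniformly on $[j-4,j+4]$. So every unit subinterval of $[j-4,j+4]$ meets $(-\infty,0)$ and is expanded by $H$. It follows that the cells of $\Gamma$ have length $1$, that $\Gamma\subset[j-3,j+3]$, and that $k\neq0$. If instead $p_u(j,0)=t\sigma$ for some $j\in N_u$, the same conclusions hold for $H^{-1}$ and $H(\Gamma)$.

In both situations, one of $\Gamma$ and $H(\Gamma)$ has length $2$, and the other has length between $2$ and $C\kappa^2$. There is a constant $b_0$ such that
\begin{equation}\label{e:half}
\|b_v-b_0\|_{W^{1/2}(\Gamma)}+\|w_u\|_{W^{1/2}(H(\Gamma))}\leq C\sigma.
\end{equation}
Indeed, take $b_0=\langle b_v\rangle_j$ in the first situation, and take $b_0=0$ and use~\eqref{e:long} in the second. Now rescale $\Gamma$ and $H(\Gamma)$ affinely onto $[-1,1]$, and let $b$ and $w$ be the rescalings of $b_v-b_0$ and $w_u$. The norms in~\eqref{e:half} do not increase. The map $H$ becomes $Ct^{-2/3}$-close to the identity, and $\eta_k$ becomes $Ct^{-2/3}$-close to $1-|x|$. By~\eqref{e:interp}, $\|w\|_{C^1}\|b'\|_\infty\leq C\kappa^2\sigma^2t^{1/10}$. Hence
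$$\Big|e_k-\int_{-1}^1(1-|x|)\,w\,b'\,dx\Big|\leq C\kappa^2\sigma^2t^{1/10-2/3}\leq C\sigma^2.$$
The last integral is at most $C\|w\|_{W^{1/2}}\|b\|_{W^{1/2}}\leq C\sigma^2$ in absolute value.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:gap}]
We have
$$\frac{\sL(u,v)}{2T}=\int_{-\infty}^0\big((\bar u+w_u)\circ H\big)\,db_v+\int_{-\infty}^0(b_u\circ H)\,d(\bar v+w_v).$$
Integrating by parts, this is equal to
\begin{multline*}
\int\alpha_v\beta_u-\int\alpha_u\beta_v+\bar u(0)b_v(0)+b_u(0)w_v(0)\\
+\int_{-\infty}^0(w_u\circ H)\,db_v-\int_{-\infty}^0(w_v\circ H^{-1})\,db_u.
\end{multline*}
The boundary terms are at most $Cp_u(0,0)p_v(0,0)\leq C\sD$, by part~4 of Lemma~\ref{l:defect}. Lemma~\ref{l:error} applies to the last two integrals, the second with the roles of $u$ and $v$ exchanged. Therefore
$$|\sL(u,v)|\leq\frac\kappa2(\nu_u+\nu_v)(L)-T\kappa\sD+C\sqrt\kappa\,\sD.$$
For large $\kappa$ we conclude by part~4 of Lemma~\ref{l:defect}.
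\end{proof}

\section{Uniform quasi-symmetry}\label{sec:uniform}

In this section we prove the following proposition. Its proof, given at the end, rests on three lemmas.

\begin{proposition}\label{p:uniform}
The limit of the conjugacies $h_n$ of Proposition~\ref{p:approx} is quasi-symmetric.
\end{proposition}

We take $n$ large and write $F,G,h$ for $F_n,G_n,h_n$. Constants may depend on $f$ and $s$, but they do not depend on $n$ unless they carry the index $n$. Objects defined for $F$ are defined in the same way for $G$.

\subsection{Preliminaries}
The points $c_F$ and $c_G$ stay away from $-1$. Put
$$\tau_F(z):=\log\frac{\Psi_F(z)}{|\Psi_F(-1)|},\qquad\Phi_F(\zeta):=i\sqrt{\eps_F^2+|\Psi_F(-1)|^{2/\ell}e^{2\zeta/\ell}}.$$
Then $\tau_F:\HH\to S$ is univalent, and $\Phi_F$ maps $\Sigma$ conformally onto $\HH\setminus(0,i\eps_F]$. The maps
$$\phi_+^F(z):=\Phi_F\big(\tau_F(z)-i\ell\pi/2\big),\qquad\phi_-^F:=-\overline{\phi_+^F}$$
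send $\HH$ univalently into itself. Their images and the gap $\Lambda_F:=\Phi_F(L)$ are pairwise disjoint. Put $\Lambda_F^+:=\Phi_F(L^+)$. For $x\in J$ the boundary values are as follows.
\begin{itemize}
\item If $x\geq F(0)$, then $\phi_\pm^F(x)$ are the two real preimages of $x$. This also defines $F$ slightly beyond $I$.
\item If $c_F\leq x\leq F(0)$, then $\phi_+^F(x)=\phi_-^F(x)\in[0,i\eps_F]$.
\item If $x<c_F$, then $\phi_\pm^F(x)=\Phi_F(\Re\tau_F(x)\mp iT)$.
\end{itemize}
Since $h(c_F)=c_G$, the formula $H(\Re\tau_F(x))=\Re\tau_G(h(x))$ for $x\in[-1,c_F)$ defines an increasing homeomorphism $H$ of $(-\infty,0]$.

We now choose radii $1<r_0<\cdots<r_5$ independent of $n$. Take $r_5$ so that $[-r_5,r_5]\subset J$ and the branches $\phi_+$ of $f$ and $Q_s$ have derivative less than $1$ on $[1,r_5]$. Take $r_4$ smaller than $\phi_+(r_5)$ for both branches, and take any $1<r_2<r_3<r_4$. Extend $h$ to an odd conjugacy on $[-r_3,r_3]$ that maps $[\phi_+^F(r_3),r_3]$ affinely onto $[\phi_+^G(r_3),r_3]$. It is bi-Lipschitz on each compact subset of $(1,r_3]$, uniformly in $n$. Finally take $1<r_0<r_1$, with $r_1$ smaller than the lower limits of $\phi_+^F(r_2)$ and $h(\phi^F_+(r_2))$. Put
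$$\Omega:=\HH\cap\{|z|<r_4\},\qquad\Delta:=\HH\cap\{r_1<|z|<r_4\},$$
$$\Theta(z):=\min(\max(|z|,r_0),r_5)-r_0.$$
Fix a smooth even function $\chi$ that equals $1$ on $[-r_2,r_2]$ and has compact support in $(-r_3,r_3)$.

A \emph{test function} is a real harmonic function $u$ on $\HH$ of finite energy such that $|\nabla u|=O(\dist(\cdot,Z)^{\gamma-1})$ on $\Omega$, for some finite set $Z\subset\R$ and some $\gamma>0$. Its boundary values are absolutely continuous on $[-r_4,r_4]$. Composition with any of the maps $\phi_\pm$ preserves test functions. Put $\|u\|:=\nu_u(\Delta)^{1/2}$. By the Harnack inequality and the trace theorem, for every compact set $K\subset\HH$,
\begin{equation}\label{e:trace}
\sup_K\big(|u-u(i)|+p_u\big)\leq C_Kp_u(i),\qquad p_u(i)+\|u-u(i)\|_{W^{1/2}(r_1<|x|<r_4)}\leq C\|u\|.
\end{equation}
For test functions $u$ and $v$ define
$$A(u,v):=\int\chi\,\big(u\circ h-u(i)\big)\,dv.$$
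Let $B$ be a large constant, to be fixed below. Given $\kappa\geq1$, put $\omega:=\kappa-B\Theta$. We say that $\kappa$ is \emph{admissible} if for all test functions $u$ and $v$,
\begin{equation}\label{e:adm}
|A(u,v)|\leq\frac12\int\omega\,d(\nu_u+\nu_v).
\end{equation}
We will show that a large admissible number can always be decreased.

\subsection{One step of the pull-back}

\begin{lemma}\label{l:carleson}
If $B$ is large and $\kappa$ is admissible, then $H$ is $\kappa$-bounded.
\end{lemma}

\begin{proof}
Let $b\in C_c^\infty(\R)$, and let $a$ be a function with $a'\in C_c^\infty((-\infty,0))$. Let $V$ be the bounded harmonic function on $S$ that equals $b$ on the upper side and $0$ on the lower side. Let $U$ be the one that equals $a$ on the upper side and has zero normal derivative on the lower side. The energy densities of $V$ and $U$ in the variable $\xi$ are $\lambda_\pi|\hat b|^2/\pi$ and $\pi|\widehat{a'}|^2/\lambda_\pi$. By Lemma~\ref{l:mass} and~\eqref{e:delta},
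$$\nu_V(S)\leq q(b)/\pi\qquad\text{and}\qquad\nu_U(S)\leq\pi\|a'\|_{L^2}^2.$$

Take the test functions $u=U\circ\tau_G$ and $v=V\circ\tau_F$. Then $v$ vanishes on $[c_F,r_4]$, and $u\circ h$ is constant on $[-r_3,-1]$. Integration by parts gives
$$A(u,v)=\int_{-\infty}^0b\,d(a\circ H)-\int\chi'\,v\,(u\circ h-u(i))\,dx.$$
Since $v$ vanishes on $[r_1,r_4]$, \eqref{e:trace} bounds the last term by $C\|u\|\|v\|$. On $\Delta$ we have $\Theta\geq r_1-r_0$. So for large $B$, this term is absorbed by the term $-B\Theta$ in~\eqref{e:adm}. By part~2 of Lemma~\ref{l:mass} we obtain
$$\Big|\int_{-\infty}^0(b\circ H^{-1})\,a'\,dx\Big|\leq\frac\kappa2\big(\pi\|a'\|_{L^2}^2+q(b)/\pi\big).$$
As $a'$ is arbitrary, this is the first inequality in~\eqref{e:carl}.

For the second one take $u=V\circ\tau_G$ and $v=U\circ\tau_F$. Now
$$A(u,v)=-\int_{-\infty}^0(b\circ H)\,a'\,dx+u(i)\int\chi'\,v\,dx.$$
Since $u$ vanishes on $[r_1,r_4]$, the last term is again at most $C\|u\|\|v\|$, and we conclude in the same way.
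\end{proof}

For test functions $u$ and $v$ put $u_\pm:=u\circ\phi_\pm^G$, $v_\pm:=v\circ\phi_\pm^F$, and
$$\sM_F(v):=\int(\omega-\one_\Delta)\,d\nu_v-\sum_\pm\int_{\phi_\pm^F(\HH)}\omega\circ(\phi_\pm^F)^{-1}\,d\nu_v.$$

\begin{lemma}\label{l:step}
There are $B$ and $\kappa_0\geq1+Br_5$, independent of $n$, such that if $\kappa\geq\kappa_0$ is admissible, then for all test functions $u$ and $v$,
$$|A(u,v)|\leq|A(u_+,v_+)|+|A(u_-,v_-)|+\tfrac12\big(\sM_G(u)+\sM_F(v)\big).$$
\end{lemma}

\begin{proof}
We may assume that $u(i)=0$. Consider
$$A':=\sum_\pm\pm\int\chi\,(u_\pm\circ h)\,dv_\pm.$$
It differs from $A(u_+,v_+)-A(u_-,v_-)$ by the terms $u_\pm(i)\int\chi'v_\pm\,dx$. These are at most $C\|u\|\|v\|$, by~\eqref{e:trace} and the choice of the radii. We split the integral defining $A'$ into four parts.

On $\{x\geq F(0)\}$, the conjugacy equation turns it into $\int(\chi\circ F)(u\circ h)\,dv$. The function $\chi-\chi\circ F$ is supported where $\phi_+^F(r_2)\leq|x|\leq r_3$. There it is uniformly smooth and $h$ is uniformly bi-Lipschitz. Since differentiation maps $W^{1/2}$ to its dual, \eqref{e:trace} shows that this part differs from $A(u,v)$ by at most $C\|u\|\|v\|$.

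On $[c_F,F(0)]$ the two summands cancel, because $h$ maps this interval onto $[c_G,G(0)]$.

On $[-1,c_F]$ we obtain $\sL(u\circ\Phi_G,v\circ\Phi_F)$, up to an error of at most $C\|u\|\|v\|$ due to the constant $u(\Phi_G(0))$.

On $[-r_3,-1]$ the maps $\phi_\pm^F$ and $\phi_\pm^G\circ h$ take values in a fixed compact subset of $\HH$. So this part is at most $C\|u\|\|v\|$.

Since $\eps_F,\eps_G>0$, the gradients of $u\circ\Phi_G$ and $v\circ\Phi_F$ decay exponentially as $x\to-\infty$. By Lemma~\ref{l:carleson} we may apply Proposition~\ref{p:gap} to these functions, with the majorants given by part~2 of Lemma~\ref{l:mass}. We conclude that $|A(u,v)|-\sum_\pm|A(u_\pm,v_\pm)|$ is at most one half of the sum of
\begin{equation}\label{e:upper}
\kappa\,\nu_v(\Lambda_F)-C^{-1}\kappa\,\nu_v(\Lambda_F^+)+C\nu_v(\Delta)
\end{equation}
and of the corresponding expression for $u$.

It remains to bound~\eqref{e:upper} by $\sM_F(v)$. Since $\omega\geq0$,
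$$\sM_F(v)\geq\int_{\Lambda_F}\omega\,d\nu_v-\nu_v(\Delta)+B\sum_\pm\int_{\phi_\pm(\HH)}\big(\Theta\circ\phi_\pm^{-1}-\Theta\big)\,d\nu_v.$$
If $\Theta(z)<\Theta(\phi_\pm(z))$, then $|z|<r_5$ and $|\phi_\pm(z)|>\max(|z|,r_0)$. On the other hand, if $|z|\leq r_5$ and $\phi_\pm(z)$ is real, then $z$ is real and $|\phi_\pm(z)|<\max(|z|,r_0)$. This also holds for the branches of $f$, to which $\phi_\pm$ converge uniformly on $\HH\cap\{|z|\leq r_5\}$. Hence the last integrand, which is bounded, is non-negative outside a fixed compact subset of $\HH$. Moreover, the points of $\Delta$ close to $\R$ lie in $\phi_+(\HH)\cup\phi_-(\HH)$, and there the integrand is at least $C^{-1}$, because $|x|+C^{-1}\leq F(x)\leq r_5$ for $r_1\leq|x|\leq r_4$. Finally, $\Theta$ vanishes on $\Lambda_F\setminus\Lambda_F^+$ outside a fixed compact subset of $\HH$. By the Harnack inequality, the mass of a fixed compact set is at most $C\nu_v(\Lambda_F^+)$. Therefore
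$$\sM_F(v)\geq\kappa\,\nu_v(\Lambda_F)-CB\,\nu_v(\Lambda_F^+)+(C^{-1}B-1)\,\nu_v(\Delta).$$
This is at least~\eqref{e:upper} if we first choose $B$ large and then $\kappa_0$ large. The same argument applies to $G$.
\end{proof}

\subsection{Consequences of critical finiteness}
A \emph{piece of level $k$} is a component of $I\setminus F^{-k}(Z)$, where $Z$ is the union of $\{-1,1\}$ and of the orbit of $0$. Since $F$ and $G$ are aperiodic and critically finite with negative Schwarzian derivative, the results of Jiang~\cite{Jia93} give the following. The lengths of the pieces tend to $0$ with the level; a piece of level $k+1$ occupies at least a proportion $C_n^{-1}$ of the piece of level $k$ containing it; and $h$ is quasi-symmetric on $I$, with a constant depending on $n$.

Put $O_F^0:=\emptyset$ and $O_F^{j+1}:=\Delta\cup\phi_+^F(O_F^j)\cup\phi_-^F(O_F^j)$. Let $O_F$ be the union of these increasing sets.

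\begin{lemma}\label{l:finite}
For all test functions $u$ and $v$ we have
$$|A(u,v)|\leq C_n(\nu_u+\nu_v)(\Omega),\qquad\nu_u(\Omega)\leq C_n\nu_u(O_G),\qquad\nu_v(\Omega)\leq C_n\nu_v(O_F).$$
\end{lemma}

\begin{proof}
The map $h$ is quasi-symmetric on $I$ and locally bi-Lipschitz outside $I$, and it conjugates two repelling germs at $1$. So it is quasi-symmetric on $[-r_3,r_3]$. Composition with a quasi-symmetric map is bounded on the homogeneous space $W^{1/2}$~\cite{BeuAhl56, NagSul95}. With the trace theorem this gives the first inequality.

By the Harnack inequality, to prove the others it suffices to show that for each $z=x+iy\in\Omega$, the set $O_F$ contains a disk of radius $y/C_n$ within distance $C_ny$ of $z$. This is clear if $y$ is not small, or if $|x|\geq r_3$. If $1+y<|x|<r_3$, some iterate of $F$ maps a disk of radius $(|x|-1)/C$ around $x$, with bounded distortion, to a neighborhood of a point of $[\phi_+^F(r_3),r_3]$. The upper half of a definite neighborhood of this point lies in $\Delta$, and the assertion follows.

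Assume that $|x|\leq1+y$. Then within distance $y$ of $x$ there is a piece $P$, of some level $k$, whose length is comparable to $y$. The iterate $F^k$ maps $P$ onto a piece $P_0$ of level $0$. Its inverse is the boundary value of a composition $\phi$ of the maps $\phi_\pm^F$. By reflection, $\phi$ extends univalently to $\C_{P_0}$. There is a level $l$ such that every piece of level $0$ compactly contains a piece of level $l$. The image under $\phi$ of such a piece has length comparable to $y$. So by the Koebe distortion theorem, the image under $\phi$ of a fixed disk compactly contained in $\Delta$ contains the required disk.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:uniform}]
We first prove that $\kappa_0$ is admissible. By Lemma~\ref{l:finite} there are admissible numbers. Let $\kappa$ be the least one in $[\kappa_0,\infty)$, and suppose by contradiction that $\kappa>\kappa_0$. We claim that for every $j\geq0$ and all test functions,
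$$2|A(u,v)|\leq\int(\omega-\one_{O_G^j})\,d\nu_u+\int(\omega-\one_{O_F^j})\,d\nu_v.$$
For $j=0$ this is~\eqref{e:adm}. Assume it holds for $j$, and apply it to $(u_\pm,v_\pm)$. Since $\omega\geq1$, part~2 of Lemma~\ref{l:mass} gives
$$\int(\omega-\one_{O_F^j})\,d\nu_{v_\pm}\leq\int_{\phi_\pm(\HH)}\omega\circ\phi_\pm^{-1}\,d\nu_v-\nu_v(\phi_\pm(O_F^j)),$$
and similarly for $u$. The claim for $j+1$ now follows from Lemma~\ref{l:step}.

Letting $j\to\infty$ and using Lemma~\ref{l:finite}, we obtain the two bounds
$$2|A(u,v)|\leq\int(\omega-C_n^{-1}\one_\Omega)\,d(\nu_u+\nu_v),\qquad2|A(u,v)|\leq2C_n(\nu_u+\nu_v)(\Omega).$$
Take their convex combination with weights $1-\eta$ and $\eta$, for a small $\eta>0$. It gives~\eqref{e:adm} with $\omega$ replaced by $(1-\eta)\omega\leq\omega-\eta$. So $\kappa-\eta$ is admissible, a contradiction.

Thus $\kappa_0$ is admissible for all large $n$. By Lemma~\ref{l:mass} and bilinearity,
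\begin{equation}\label{e:final}
|A(u,v)|\leq C\sqrt{E(u)E(v)}.
\end{equation}
Let $J_1=[x-t,x]$ and $J_2=[x,x+t]$ be contained in $I$, with $t<r_2-1$, and suppose that $R:=|h(J_2)|/|h(J_1)|\geq4$. There is a smooth function that equals $1$ on $h(J_1)$, vanishes at distance at least $|h(J_2)|$ from $h(x)$, and whose Poisson extension $u$ has energy at most $C/\log R$. There is also a smooth function that equals $1$ on $J_2$, vanishes outside $[x-t,x+2t]$, and whose Poisson extension $v$ has energy at most $C$. Then $A(u,v)=1$, so~\eqref{e:final} gives $\log R\leq C$. The reciprocal ratio is bounded in the same way.

These bounds are independent of $n$, so they hold for the limit of the maps $h_n$. For $t\geq r_2-1$ the corresponding ratios of the limit are bounded by compactness. This completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BeuAhl56} A.~Beurling and L.~Ahlfors, \emph{The boundary correspondence under quasiconformal mappings}, Acta Math. 96 (1956), 125--142.

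\bibitem{ClavS18} T.~Clark and S.~van Strien, \emph{Quasisymmetric rigidity in one-dimensional dynamics}, arXiv:1805.09284.

\bibitem{DouHub85} A.~Douady and J.~H.~Hubbard, \emph{On the dynamics of polynomial-like mappings}, Ann. Sci. \'Ecole Norm. Sup. 18 (1985), 287--343.

\bibitem{EstdF18} G.~Estevez and E.~de Faria, \emph{Real bounds and quasisymmetric rigidity of multicritical circle maps}, Trans. Amer. Math. Soc. 370 (2018), 5583--5616.

\bibitem{GraSwi97} J.~Graczyk and G.~\'Swi\c{a}tek, \emph{Generic hyperbolicity in the logistic family}, Ann. of Math. 146 (1997), 1--52.

\bibitem{Jia93} Y.~Jiang, \emph{Geometry of geometrically finite one-dimensional maps}, Comm. Math. Phys. 156 (1993), 639--647.

\bibitem{Jia96} Y.~Jiang, \emph{Renormalization and geometry in one-dimensional and complex dynamics}, World Scientific, 1996.

\bibitem{Koz03} O.~Kozlovski, \emph{Axiom A maps are dense in the space of unimodal maps in the $C^k$ topology}, Ann. of Math. 157 (2003), 1--43.

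\bibitem{KSvS07} O.~Kozlovski, W.~Shen and S.~van Strien, \emph{Rigidity for real polynomials}, Ann. of Math. 165 (2007), 749--841.

\bibitem{Li13} H.~Li, \emph{Interval maps quasi-symmetrically conjugated to a piecewise affine map}, arXiv:1309.7593.

\bibitem{Lyu97} M.~Lyubich, \emph{Dynamics of quadratic polynomials, I--II}, Acta Math. 178 (1997), 185--297.

\bibitem{dMvS93} W.~de Melo and S.~van Strien, \emph{One-dimensional dynamics}, Springer, 1993.

\bibitem{MilThu88} J.~Milnor and W.~Thurston, \emph{On iterated maps of the interval}, Lecture Notes in Math. 1342, Springer, 1988, 465--563.

\bibitem{NagSul95} S.~Nag and D.~Sullivan, \emph{Teichm\"uller theory and the universal period mapping via quantum calculus and the $H^{1/2}$ space on the circle}, Osaka J. Math. 32 (1995), 1--34.

\bibitem{Pee75} J.~Peetre, \emph{On spaces of Triebel--Lizorkin type}, Ark. Mat. 13 (1975), 123--130.

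\bibitem{Pic17} G.~Pick, \emph{\"Uber die konforme Abbildung eines Kreises auf ein schlichtes und zugleich beschr\"anktes Gebiet}, Sitzungsber. Akad. Wiss. Wien 126 (1917), 247--263.

\bibitem{Sma26} D.~Smania, \emph{Monotonicity of entropy and density of hyperbolicity for $|x|^\ell+c$ with real critical order $\ell>1$}, arXiv:2612.28929.

\bibitem{vS10} S.~van Strien, \emph{One-dimensional dynamics in the new millennium}, Discrete Contin. Dyn. Syst. 27 (2010), 557--588.

\bibitem{Sul92} D.~Sullivan, \emph{Bounds, quadratic differentials, and renormalization conjectures}, AMS Centennial Publications, Vol.~II, 1992, 417--466.

\end{thebibliography}

\end{document}
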